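\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\CJ}{\mathcal{J}}
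\newcommand{\CT}{\mathcal{T}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[Fundamental Fourier coefficients of cusp forms]{Fundamental Fourier coefficients of cusp forms on symplectic, unitary and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that cusp forms of arbitrary level on $\mathrm{Sp}_{2n}$, on $\mathrm{SU}(n,n)$, and on orthogonal groups of Witt index at least two have nonzero Fourier coefficients whose discriminant is squarefree away from the level. The base field is any number field, the forms need not be holomorphic, and local conditions may be imposed at the level. The only possible exceptions are symplectic and orthogonal forms whose discriminants lie in finitely many square classes. In particular, Hermitian cusp forms of level one are determined by their fundamental Fourier coefficients, in every degree and for every imaginary quadratic field. The proof combines the Fourier--Jacobi induction of B\"ocherer and Das with a squarefree sieve for arbitrary smooth square-integrable functions on the metaplectic cover of $\SL_2$.
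\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The Fourier coefficients of a Siegel modular form are indexed by integral quadratic forms $T$. Integral representations of $L$-functions often unfold to a single coefficient, and the local integrals are most accessible when $T$ has fundamental discriminant. This is the case in the work of Furusawa on $\mathrm{GSp}_4\times\GL_2$ \cite{Fur} and of Pollack on $\mathrm{GSp}_6$ \cite{Pol}. One therefore wants to know that a nonzero form has a nonzero \emph{fundamental} Fourier coefficient.

Two weaker statements are known in great generality. J.-S. Li \cite{Li92} showed that cusp forms on classical groups are nonsingular, so that in the symplectic case some coefficient with $\det T\neq0$ survives. Zagier \cite{Zag} and Yamana \cite{Yam} showed that holomorphic forms are determined by their coefficients with primitive index.

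The first general result on fundamental coefficients is due to Saha \cite{Sah}, who treated holomorphic Siegel cusp forms of degree two and level one. It was extended to forms of squarefree level, under newform hypotheses, by Saha--Schmidt \cite{SS} and Marzec \cite{Mar}, and refined quantitatively by J\"a\"asaari--Lester--Saha \cite{JLS}. B\"ocherer and Das \cite{BD22} treated holomorphic Siegel modular forms of level one in every degree, and later forms on $\Gamma_0(N)$ under hypotheses on $N$ and on the form \cite{BD24}. Anamby and Das \cite{AD} treated Hermitian cusp forms of degree two for imaginary quadratic fields of class number one.

All of these results on fundamental coefficients concern holomorphic forms over $\Q$. In this paper we solve the problem for cusp forms of arbitrary level and archimedean type over any number field, for symplectic, unitary and orthogonal groups at once. To our knowledge the result is new even for holomorphic forms over $\Q$ in three cases: Siegel forms on general congruence subgroups, Hermitian forms of general degree, and forms on $\SO(2,l)$ for general $l$.

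\subsection{The main theorem}\label{ss:main}
Let $F$ be a number field with ring of adeles $\A$, and fix a nontrivial character $\psi$ of $F\backslash\A$. We consider a group $G$ over $F$ with an abelian unipotent subgroup $N=\{\bn(\beta):\beta\in J\}$. The space $J$ carries a pairing $\langle\ ,\ \rangle$ and a determinant of degree $n$. We also fix compact open subgroups $K_v\subset G(F_v)$ and an ideal $\fd\subset O_F$. There are three cases.

\smallskip
\noindent\emph{Cases \textup{(Sp)} and \textup{(U)}.} Let $E=F$ in case (Sp), and let $E/F$ be a quadratic field extension in case (U). Write $g^*$ for the conjugate transpose. Put
\[
G=\Bigl\{g\in\SL_{2n}(E): g\begin{psmallmatrix}&1_n\\-1_n&\end{psmallmatrix}g^*=\begin{psmallmatrix}&1_n\\-1_n&\end{psmallmatrix}\Bigr\},\qquad \bn(\beta)=\begin{psmallmatrix}1_n&\beta\\&1_n\end{psmallmatrix}.
\]
Here $J=\{\beta\in M_n(E):\beta^*=\beta\}$ and $\langle T,\beta\rangle=\tr(T\beta)$. Let $K_v$ be the group of integral matrices in $G(F_v)$. Let $\fd=4O_F$ in case (Sp), and let $\fd$ be the discriminant of $E/F$ in case (U).

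\smallskip
\noindent\emph{Case \textup{(O)}.} Let $(V,Q_V)$ be a nondegenerate quadratic space of Witt index at least two, with bilinear form normalized by $(x,x)=2Q_V(x)$. Write
\[
V=\langle e_1,f_1\rangle\perp J,\qquad J=\langle e_2,f_2\rangle\perp X_0,
\]
where $(e_i,f_i)$ are hyperbolic pairs, and put $G=\SO(V)$. For an isotropic vector $e$ and $\beta\perp e$ we have the Eichler transformation
\[
\mathrm{E}(e,\beta)x=x+(x,e)\beta-(x,\beta)e-Q_V(\beta)(x,e)e.
\]
Put $\bn(\beta)=\mathrm{E}(e_1,\beta)$, $\langle T,\beta\rangle=(T,\beta)$, $\det T=Q_V(T)$, $n=2$ and $\fd=O_F$. Fix a lattice $\Lambda_0\subset X_0$ on which $Q_V$ is integral, and let $L$ be the lattice spanned by $\Lambda_0$ and the $e_i,f_i$. Let $K_v$ be the subgroup of $\SO(L_v)$ acting trivially on $L_v^\vee/L_v$.

\smallskip
We call the following the \emph{half-integral case}: (Sp) with $n$ even, or (O) with $\dim V$ odd. Let $G_\infty$ be the identity component of $G(F_\infty)$.

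\begin{definition}
Let $\varphi$ be a smooth function on $G(F)\backslash G(\A)$. For $T\in J(F)$ put
\[
W_T(\varphi,g)=\int_{J(F)\backslash J(\A)}\varphi(\bn(\beta)g)\,\psi(-\langle T,\beta\rangle)\,d\beta .
\]
The \emph{support} $\Supp(\varphi)$ is the set of $T$ for which $W_T(\varphi,\cdot)$ is not identically zero on $G_\infty$. The \emph{discriminant} of a nondegenerate $T$ is the fractional ideal $d(T)=\fd^{\lfloor n/2\rfloor}\det T$.
\end{definition}

For a holomorphic form of scalar weight, $\Supp(\varphi)$ is the set of indices of the nonzero classical Fourier coefficients. In case (Sp), $d(T)$ is generated by $\det(2T)$ for $n$ even and by $\frac12\det(2T)$ for $n$ odd.

\begin{theorem}\label{thm:main}
Let $\varphi$ be a cusp form on $G(F)\backslash G(\A)$, or more generally a smooth function whose derivatives of all orders are bounded. Let $S$ be a finite set of finite places such that $\varphi$ is $K_v$-invariant and $\psi_v$ is unramified for every $v\notin S$. Let $\Omega\subset J(F_S)$ be open, and put
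\[
\CT=\{T\in\Supp(\varphi)\cap\Omega:\det T\neq0\}.
\]
Assume that $\CT$ is nonempty. In the half-integral case, assume also that the determinants of the elements of $\CT$ meet infinitely many square classes.

Then for every finite set $\Sigma$ of finite places outside $S$ there is $T\in\CT$ with
\[
v(d(T))\leq1\quad\text{for all }v\notin S,\qquad v(d(T))\leq0\quad\text{for all }v\in\Sigma .
\]
The determinants of these $T$ meet infinitely many square classes.
\end{theorem}

\begin{remark}
The assumptions on $\CT$ are consequences of the conclusion, so they are necessary. If $\varphi$ is a cusp form that is not identically zero on $G_\infty$, and $\Omega=J(F_S)$, then $\CT$ is nonempty (Proposition \ref{prop:nonsingular}). In cases (Sp) and (U) this applies to every nonzero cusp form, by strong approximation. Nothing can be asserted at the places of $S$ in general, as the oldforms $f(pZ)$ show.
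\end{remark}

\begin{example}
Without the hypothesis on square classes there may be no fundamental coefficient at all. Let $M$ be the $E_8$ lattice. For $x\in M^8$, let $\det x$ be its determinant in a fixed basis of $M$. Choose $x_0$ with $\det x_0\equiv2\pmod5$. Then
\[
\sum_{x\in x_0+5M^8}\det x\cdot e^{\pi i\tr((x,x)Z)}
\]
is a cusp form of degree $8$ and weight $5$, whose level is a power of $5$. It is nonzero, since terms with the same Gram matrix have the same determinant. Every discriminant that occurs is a square greater than $1$ and prime to $5$. Compare the distinguished cusp forms of \cite{Li89}.
\end{example}

\subsection{Holomorphic forms and Bessel periods}
We next state the consequences for classical modular forms. In the half-integral case, a lower bound on the weight excludes the exceptions.

\begin{corollary}\label{cor:classical}
Let $f$ be a nonzero holomorphic cusp form of integral weight $k$, with Fourier coefficients $a(T)$.
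\begin{enumerate}
\item Suppose that $f$ is a Hermitian form of degree $n$ for $\mathrm{SU}(n,n;O_E)$, where $E$ is any imaginary quadratic field, of discriminant $D_E$. Then infinitely many squarefree integers prime to $D_E$ have the form $|D_E|^{\lfloor n/2\rfloor}\det T$ with $a(T)\neq0$.
\item Suppose that $f$ is a form for the stable special orthogonal group of an even lattice $L$ of signature $(2,l)$ that splits two hyperbolic planes. If $l$ is odd, assume $k>(l+1)/2$. Then infinitely many rational numbers whose numerator is squarefree and prime to $2\det L$ have the form $Q_V(T)$ with $a(T)\neq0$.
\item Suppose that $f$ is a Siegel form of degree $n$ for a principal congruence subgroup $\Gamma(M)$. If $n$ is even, assume $k>n/2+1$. Let $a(T^0)\neq0$ and $r\geq1$. Then there are indices $T\equiv T^0\pmod{M^r}$ with $a(T)\neq0$ and with infinitely many different discriminants, all squarefree away from $M$.
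\end{enumerate}
\end{corollary}

Thus, in (3), $f$ has a nonzero coefficient of squarefree discriminant if and only if it has one whose discriminant is squarefree at the primes dividing $M$.

\begin{corollary}\label{cor:bessel}
Let $\varphi$ be a cusp form on $\mathrm{PGSp}_4\simeq\SO_5$ over $F$ satisfying the assumptions of Theorem \ref{thm:main}, where $S$ contains the places above $2$. Then there are infinitely many quadratic fields $F'/F$ for which $\varphi$ has a nonzero Bessel coefficient with respect to a character of $\A^\times F'^\times\backslash\A_{F'}^\times$ that is unramified at all finite places outside $S$.
\end{corollary}

\subsection{Proof strategy}
We describe the argument in case (Sp). Let $T_j$ be the upper left $j\times j$ block of $T$, and put $\xi_j=\det T_j/\det T_{j-1}$. Following B\"ocherer and Das \cite{BD22}, we make $\det T_j$ squarefree by induction on $j$.

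Once $T_{j-1}$ is fixed, the possible values of $\xi_j$ are the exponents of a space of functions on the metaplectic cover of $\SL_2$. At each of the finitely many places $v$ dividing $\det T_{j-1}$, we can arrange that $v(\xi_j)\leq0$. Otherwise these functions would be invariant under two opposite unipotent subgroups that generate $\SL_2(F_v)$, and hence would be constant. This step uses no information about the finite Weil representation involved, so it is uniform in the group. A variant gives the sharp valuation at the places dividing $\fd$.

At the remaining places we need a sieve, as in \cite{Sah}. When $\varphi$ is not holomorphic, the functions to be sieved are in general not finite sums of eigenforms. We therefore work directly in $L^2$. We weight each exponent by its mass on a long closed horosphere. A Hecke operator then bounds the mass of the exponents divisible by $\varpi_v^2$, uniformly in the horosphere.

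\subsection{Open problems}
Several natural questions are not settled here.

First, our argument is archimedean and says nothing about Fourier coefficients modulo a prime.

Second, it requires boundedness and is not quantitative. In particular it does not recover the results of \cite{BD22} on noncuspidal forms, on prime discriminants in odd degree, or on the number of discriminants obtained.

Third, orthogonal groups of Witt index one contain no suitable Jacobi group and need a different method.

\subsection{The structure of the paper}
Part \ref{part:one} concerns groups of rank one. We prove the vanishing lemma and the sieve in \S\ref{sec:mp}, and carry them over to Jacobi groups in \S\ref{sec:jacobi}. In Part \ref{part:two}, we construct the chain of Jacobi groups in \S\ref{sec:FJ}, and prove the theorem and its corollaries in \S\ref{sec:proof}.

\subsection{Notation and conventions}

\subsubsection{Places}
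The letters $v,w$ denote finite places of $F$ and also their normalized valuations, with $v(0)=\infty$. We write $O_v$, $\varpi_v$ and $q_v$ for the valuation ring, a uniformizer and the size of the residue field. We say that $\psi_v$ is unramified if its conductor is $O_v$. For a finite set $S$ of finite places, put $F_S=\prod_{v\in S}F_v$ and
\[
\Sel(S)=\{d\in F^\times/F^{\times2}: v(d)\text{ is even for all }v\notin S\}.
\]
This group is finite.

\subsubsection{Functions}
A function on an adelic group is \emph{smooth} if it is $C^\infty$ at infinity and is fixed by a compact open subgroup at the finite places. It is \emph{of class $\mathcal B$} if, in addition, it and all its right derivatives are bounded. Cusp forms on $G$ are of class $\mathcal B$ and tend to zero at infinity. We write $R$ for right translation. Adelic quotients carry probability measures.

\part{Rank one theory}\label{part:one}

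\section{A squarefree sieve on the metaplectic group}\label{sec:mp}
In this section, we prove the two results on $\SL_2$ used in the induction: a vanishing lemma at one place, and a sieve at all places together.

\subsection{The vanishing lemma}
In $\SL_2$, put
\[
\bn(b)=\begin{psmallmatrix}1&b\\&1\end{psmallmatrix},\quad \bn^-(b)=\begin{psmallmatrix}1&\\b&1\end{psmallmatrix},\quad \bm(a)=\begin{psmallmatrix}a&\\&a^{-1}\end{psmallmatrix},\quad \bw=\begin{psmallmatrix}&1\\-1&\end{psmallmatrix}.
\]
Let $\Mp$ be the metaplectic double cover of $\SL_2(\A)$. Let $\Mp_\infty$ and $\Mp_v$ be the preimages of $\SL_2(F_\infty)$ and $\SL_2(F_v)$. We use the standard splittings over $\SL_2(F)$, over $\bn(\A)$, and over $\SL_2(O_v)$ for $v\nmid2$. The cover $\Mp_v$ does not split.

Every function $h$ on $\SL_2(F)\backslash\Mp$ below is either genuine or a pullback from $\SL_2(\A)$. Thus $|h|$ is a function on $\SL_2(\A)$. For smooth $h$ and $\xi\in F$, put
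\[
W_\xi(h,g)=\int_{F\backslash\A}h(\bn(b)g)\psi(-\xi b)\,db .
\]
We call $\xi$ an \emph{exponent} of $h$ if $W_\xi(h,\cdot)$ is not identically zero on $\Mp_\infty$.

The following argument goes back to Atkin and Lehner \cite{AL}. A closely related adelic statement is \cite[Lemma 13.6]{Zha}.

\begin{lemma}\label{lem:vanish}
Suppose that $\psi_v$ is unramified. Let $\mathcal W$ be a space of smooth functions on $\SL_2(F)\backslash\Mp$ that is stable under the preimage of $\SL_2(O_v)$. If every exponent $\xi$ of every $h\in\mathcal W$ satisfies $v(\xi)\geq1$, then $\mathcal W$ consists of constants.
\end{lemma}

\begin{proof}
Let $h\in\mathcal W$ and $b\in\varpi_v^{-1}O_v$. For $g\in\Mp_\infty$ we have
\[
h(g\bn(b))=\sum_\xi\psi_v(\xi b)W_\xi(h,g)=h(g).
\]
By strong approximation, $\SL_2(F)\Mp_\infty$ is dense in $\Mp$. Hence $\bn(b)$ fixes $h$.

The pointwise stabilizer of $\mathcal W$ in $\Mp_v$ is normalized by a lift of $\bw$. It therefore also contains lifts of the elements of $\bn^-(\varpi_v^{-1}O_v)$. The groups $\bn(\varpi_v^{-1}O_v)$ and $\bn^-(\varpi_v^{-1}O_v)$ generate $\SL_2(F_v)$. Since the cover does not split, the stabilizer is all of $\Mp_v$. Finally, $\SL_2(F)\Mp_v$ is dense in $\Mp$, so $h$ is constant.
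\end{proof}

\subsection{Spectral bounds}
Let $L^2$ denote either the genuine or the nongenuine part of $L^2(\SL_2(F)\backslash\Mp)$. A \emph{smooth vector} is a smooth function whose derivatives of all orders lie in $L^2$. Orthogonal projections onto closed invariant subspaces preserve smooth vectors.

In the nongenuine case, let $\Theta$ be the space of constants. In the genuine case, for $d\in F^\times/F^{\times2}$, let $\Theta_d$ be the closure of the space of theta functions attached to the quadratic form $dx^2$. The spaces $\Theta_d$ are invariant and mutually orthogonal, and we let $\Theta$ be their Hilbert sum. Every exponent of a smooth vector of $\Theta_d$ has the form $dx^2$ with $x\in F$.

We use the following known description of the rest of the spectrum. Put $\theta=7/32$.

\begin{theorem}\label{thm:spectral}
Suppose that $v\nmid2$ and that $\psi_v$ is unramified. Then $\Theta^\perp$ is a direct integral of irreducible representations with the following property. If the component at $v$ is spherical, it is the spherical constituent of the normalized principal series attached to an unramified character $\chi$ of $F_v^\times$ with $q_v^{-\theta}\leq|\chi(\varpi_v)|\leq q_v^{\theta}$.
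\end{theorem}

\begin{proof}
The continuous spectrum is induced from unitary characters \cite{MW}, and the residual spectrum lies in $\Theta$. Nongenuine cuspidal representations occur in restrictions of cuspidal representations of $\GL_2$ \cite{LL}. Genuine cuspidal representations orthogonal to $\Theta$ correspond to cuspidal representations of $\mathrm{PGL}_2$, compatibly with Satake parameters \cite{Wa80,Wa91}. The bound $7/64$ of \cite{BB} for $\GL_2$ gives the exponent $7/32$ in the first case and $7/64$ in the second.
\end{proof}

Fix such a place $v$, and write $q=q_v$, $\varpi=\varpi_v$ and $K=\SL_2(O_v)$. Choose a lift $\tilde{\bm}\in\Mp_v$ of $\bm(\varpi)$. Let $\mathsf T_v$ be the Hecke operator attached to $K\tilde{\bm}K$, which is a union of $q^2+q$ cosets of $K$. Let $P_v$ be the operator of averaging over $\bn(\varpi^{-2}O_v)$. It is an orthogonal projection. On $\Mp_\infty$, it retains exactly the Fourier terms with $v(\xi)\geq2$.

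The usual coset representatives are $\bn(b)\bm(\varpi)$ for $b\in O_v/\varpi^2$, then $\bn(b/\varpi)$ for $b\in(O_v/\varpi)^\times$, and finally $\bm(\varpi)^{-1}$. On $K$-fixed vectors they give
\begin{equation}\label{eq:hecke}
\mathsf T_v=q^2R(\tilde{\bm})P_v+\sum_{b\in(O_v/\varpi)^\times}\pm R(\bn(b/\varpi))\pm R(\tilde{\bm})^{-1}.
\end{equation}
The signs will not matter.

\begin{lemma}\label{lem:hecke}
Let $h$ be a $K$-fixed smooth vector.
\begin{enumerate}
\item If $h\in\Theta^\perp$, then $\|\mathsf T_vh\|\leq3q^{1+\theta}\|h\|$ and $\|P_vh\|\leq4q^{\theta-1}\|h\|$.
\item If $h\in\Theta_d$ and $v(d)$ is odd, then $h=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the coset representatives to the spherical vector of a principal series, and evaluate at the identity. This shows that the eigenvalue of $\mathsf T_v$ has absolute value at most $q|\chi(\varpi)|+(q-1)+q|\chi(\varpi)|^{-1}$. The first bound in (1) now follows from Theorem \ref{thm:spectral}, and the second from \eqref{eq:hecke}.

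In (2), each nonzero exponent is integral at $v$ and has odd valuation. So $h$ is constant by Lemma \ref{lem:vanish}. A genuine constant function is zero.
\end{proof}

\subsection{Horospheres}
Fix a compact neighborhood $C$ of the identity in $\SL_2(F_\infty)$. For $a\in\A^\times$, put
\[
M_a(h)=\int_C\int_{F\backslash\A}|h(\bn(b)\bm(a)c)|^2\,db\,dc .
\]
For $y>0$, let $a_y$ be the idele equal to $y$ at every infinite place and to $1$ at every finite place.

\begin{lemma}\label{lem:horo}
Let $h\in L^2$ be continuous. Suppose that $|h|$ is fixed by a compact open subgroup $K'\subset\SL_2(\A_f)$.
\begin{enumerate}
\item We have $M_a(h)\leq A(1+|a|^2)\|h\|^2$ for all $a$, where $A$ depends only on $K'$ and $C$.
\item We have $\liminf_{y\to0}M_{a_y}(h)\geq\vol(C)\|h\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $D=CK'$ and $\kappa(g)=\int_\A1_D(\bm(a)^{-1}\bn(b)g)\,db$. Up to a fixed constant, $M_a(h)$ equals
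\[
\int_{\SL_2(F)\backslash\SL_2(\A)}|h(g)|^2\sum_{\gamma\in\bn(F)\backslash\SL_2(F)}\kappa(\gamma g)\,dg .
\]
The function $\kappa$ is $O(|a|^2)$ and is supported on $\bn(\A)\bm(a)D$. The cosets $\gamma$ correspond to the nonzero row vectors $\rho=(0,1)\gamma\in F^2$. It is therefore enough to show, uniformly in $g$, that
\[
\#\{\rho: a\rho g\in(0,1)D\}=O(1+|a|^{-2}).
\]

If two such vectors $\rho,\rho'$ are not proportional, the product formula gives
\[
|\det(a\rho g,a\rho'g)|=|a|^2 .
\]
Fix an infinite place $\sigma$. By cutting $\mathbb P^1(F_\sigma)$ into small pieces, we divide the compact set $(0,1)D$ into $O(1+|a|^{-2})$ parts, on each of which all determinants have adelic absolute value less than $|a|^2$. The vectors $\rho$ belonging to one part are thus proportional. Their ratios lie in $F$ and in a compact subset of $\A$ depending only on $D$. Hence each part contributes $O(1)$.

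(2) Let $\Psi$ be a continuous, compactly supported, $K'$-invariant function on $\SL_2(F)\backslash\SL_2(\A)$. Then
\[
\lim_{y\to0}\int_{F\backslash\A}\Psi(\bn(b)\bm(a_y))\,db=\int\Psi .
\]
By strong approximation, this is the equidistribution of expanding horospheres for an irreducible lattice in $\SL_2(F_\infty)$, a consequence of Howe--Moore mixing \cite[\S2]{KM}. Apply it to the right translates by $c\in C$ of a function $0\leq\Psi\leq|h|^2$. Then integrate over $C$ and let $\Psi$ increase to $|h|^2$.
\end{proof}

\subsection{The sieve}
For holomorphic cusp forms over $\Q$, results of the following kind are proved in \cite{Sah,AD}.

\begin{theorem}\label{thm:sieve}
Let $S$ be a finite set of finite places, containing those above $2$ and those at which $\psi$ is ramified. Let $h\notin\Theta$ be a smooth vector fixed by $\SL_2(O_v)$ for all $v\notin S$. Then the exponents $\xi$ of $h$ such that
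\[
v(\xi)\in\{0,1\}\quad\text{for all }v\notin S
\]
meet infinitely many square classes.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:hecke}(2), the nonzero exponents of the projection of $h$ to $\Theta$ have classes in $\Sel(S)$. We may therefore assume that $0\neq h\in\Theta^\perp$. All exponents are integral outside $S$.

\smallskip
\noindent\emph{Step 1: avoiding finitely many square classes.}
Given finitely many square classes, there are infinitely many places $v_1\notin S$ at which all of them become trivial. Take one, and write $q=q_{v_1}$ and $\varpi=\varpi_{v_1}$. On $O_{v_1}$, expand the indicator function of the nonsquare units as $\sum_{b\bmod\varpi}c_b\psi_{v_1}(b\xi/\varpi)$. Then $c_0=(q-1)/2q$, and $\sum|c_b|\leq q^{1/2}$ by Parseval and Cauchy--Schwarz. Put
\[
h_1=\sum_bc_bR(\bn(b/\varpi))h .
\]
For $b\neq0$ we have $\langle R(\bn(b/\varpi))h,h\rangle=\pm\langle\mathsf T_{v_1}h,h\rangle/(q^2+q)$. Hence
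\[
|\langle h_1,h\rangle|\geq\bigl(c_0-3q^{\theta-1/2}\bigr)\|h\|^2,
\]
which is positive for large $q$. The exponents of $h_1$ are exponents of $h$ that are nonsquare units at $v_1$.

Replace $h$ by $h_1$ and $S$ by $S\cup\{v_1\}$. It now suffices to find a single exponent with $v(\xi)\leq1$ for all $v\notin S$. In the rest of the proof, $v$ runs over the places outside $S$.

\smallskip
\noindent\emph{Step 2: small places.}
For $a=a_y$ with $y\leq1$, define the mass of $\xi$ by
\[
\mu_a(\xi)=\int_C|W_\xi(h,\bm(a)c)|^2\,dc .
\]
Any $\xi$ of positive mass is an exponent. Put $h_z=\prod_{q_v\leq z}(1-P_v)h$. By Parseval, $M_a(h_z)$ is the total mass of the $\xi$ such that $v(\xi)\leq1$ whenever $q_v\leq z$.

Each $h_z$ is nonzero. Indeed, a vector of $\Theta^\perp$ fixed by both $\SL_2(O_v)$ and $P_v$ vanishes by Lemma \ref{lem:vanish}, and we apply this to one factor at a time.

Since $2-2\theta>1$, we can choose $z_0$ with $\sum_{q_v>z_0}16q_v^{2\theta-2}\leq1/2$. We also take $z_0$ so large that some $v$ has $q_v\leq z_0$; this removes $\xi=0$. The $P_v$ are commuting orthogonal projections. For $z\geq z_0$, Lemma \ref{lem:hecke}(1) therefore gives
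\[
\|h_z\|^2\geq\|h_{z_0}\|^2-\sum_{q_v>z_0}\|P_vh_{z_0}\|^2\geq\tfrac12\|h_{z_0}\|^2 .
\]
By Lemma \ref{lem:horo}(2), there is a constant $\delta>0$, independent of $z\geq z_0$, such that
\begin{equation}\label{eq:small}
\liminf_{y\to0}M_{a_y}(h_z)\geq\delta .
\end{equation}

\smallskip
\noindent\emph{Step 3: intermediate places.}
Let $Y\geq1$, and suppose that $|a|^2q_v^2\leq Y$. Right translation by $\bn(F_v)$ does not change any of the quantities $M_{a'}$. Right translation by $\tilde{\bm}^{-1}$ replaces $a'$ by $a'\varpi_v^{-1}$. Solving \eqref{eq:hecke} for $P_v$, we obtain
\[
q_v^2M_a(P_vh)^{1/2}\leq M_{a\varpi_v^{-1}}(\mathsf T_vh)^{1/2}+q_vM_{a\varpi_v^{-1}}(h)^{1/2}+M_{a\varpi_v^{-2}}(h)^{1/2}.
\]
The functions $h$ and $\mathsf T_vh$ have a common level that is independent of $v$. Moreover $|a\varpi_v^{-1}|^2\leq Y$ and $|a\varpi_v^{-2}|^2\leq Yq_v^2$. Lemmas \ref{lem:hecke}(1) and \ref{lem:horo}(1) now give
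\begin{equation}\label{eq:middle}
\sum_{v(\xi)\geq2}\mu_a(\xi)=M_a(P_vh)\ll Yq_v^{2\theta-2}.
\end{equation}
The implied constant is independent of $v$, $a$ and $Y$.

\smallskip
\noindent\emph{Step 4: large places.}
For $t\in F_\infty$ we have
\[
W_\xi(h,\bm(a)\bn(t)c)=\psi(a^2\xi t)W_\xi(h,\bm(a)c).
\]
Differentiate at $t=0$. Since $c$ stays in a compact set, the left side becomes a bounded linear combination of Fourier coefficients of the first derivatives of $h$. Parseval and Lemma \ref{lem:horo}(1) then yield
\[
\sum_\xi\|a^2\xi\|^2\mu_a(\xi)\ll1,
\]
where $\|\cdot\|$ is a Euclidean norm on $F_\infty$.

The exponents lie in a fixed fractional ideal. Suppose that a nonzero exponent $\xi$ has $v(\xi)\geq2$ for some $v$ with $|a|^2q_v^2>Y$. Then $|a|^2|N_{F/\Q}\xi|\gg Y$, so $\|a^2\xi\|\gg Y^{1/[F:\Q]}$. The total mass of all such exponents is therefore
\begin{equation}\label{eq:large}
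O\bigl(Y^{-2/[F:\Q]}\bigr).
\end{equation}

\smallskip
Now choose $Y$ so that \eqref{eq:large} is at most $\delta/4$. Then choose $z\geq z_0$ so that the sum of the bounds \eqref{eq:middle} over $q_v>z$ is at most $\delta/4$. By \eqref{eq:small}, for small $y$ the elements $\xi$ with $v(\xi)\leq1$ for all $v\notin S$ have positive total mass.
\end{proof}

\section{Jacobi groups}\label{sec:jacobi}
In this section, we recall the adelic theta decomposition (cf.\ \cite{Ike}) and use it to restate the results of \S\ref{sec:mp} for Jacobi groups.

\subsection{Theta decomposition}
Let $(X,Q)$ be a nondegenerate quadratic space over $F$, possibly zero. Put $B(u,u')=Q(u+u')-Q(u)-Q(u')$. The Jacobi group is $\CJ=H\rtimes\SL_2$. Here the Heisenberg group $H$ is generated by two copies $\bx(X)$ and $\by(X)$ of $X$, together with central elements $\bz(t)$. The remaining relations are
\begin{equation}\label{eq:jacobi}
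\begin{gathered}
\by(u)\,\bx(u')\bn(b)\,\by(u)^{-1}=\bx(u'+bu)\,\bn(b)\,\bz\bigl(B(u,u')+bQ(u)\bigr),\\
\bw\bx(u)\bw^{-1}=\by(u),\qquad\bw\by(u)\bw^{-1}=\bx(-u).
\end{gathered}
\end{equation}

\begin{definition}
A \emph{Jacobi function} is a function $f$ of class $\mathcal B$ on $\CJ(F)\backslash\CJ(\A)$ such that $f(\bz(t)r)=\psi(t)f(r)$. For $\mu\in X(F)$ and $t\in F$, put
\[
f_{\mu,t}(r)=\int_{X(F)\backslash X(\A)}\int_{F\backslash\A}f(\bx(u)\bn(b)r)\,\psi(-B(\mu,u)-tb)\,db\,du .
\]
Let $\Supp(f)$ be the set of pairs $(\mu,t)$ for which $f_{\mu,t}$ is not identically zero on $\CJ(F_\infty)$. For such a pair, we call $t-Q(\mu)$ an \emph{exponent} of $f$.
\end{definition}

The set $\CJ(F)\CJ(F_\infty)$ is dense in $\CJ(\A)$, so a nonzero Jacobi function has nonempty support.

The Weil representation $\omega$ of $H(\A)\rtimes\Mp$ acts on Schwartz functions $\Phi$ on $X(\A)$. It has central character $\psi$ and satisfies
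\[
\omega(\bx(u)\bn(b))\Phi(\mu)=\psi(B(\mu,u)+bQ(\mu))\Phi(\mu),\qquad\omega(\by(u))\Phi(\mu)=\Phi(\mu+u).
\]
It is unitary, and it is genuine exactly when $\dim X$ is odd. The function $\vartheta_\Phi(r)=\sum_{\mu\in X(F)}\omega(r)\Phi(\mu)$ is left $\CJ(F)$-invariant \cite{Wei}. For a Jacobi function $f$ and $g\in\Mp$, put
\[
h_\Phi(g)=\int_{H(F)\backslash H(\A)}f(rg)\overline{\vartheta_\Phi(rg)}\,dr .
\]

\begin{lemma}\label{lem:theta}
The functions $h_\Phi$ have the following properties.
\begin{enumerate}
\item We have $|h_\Phi(g)|\leq\|\Phi\|_2\sup_{r\in H(\A)}|f(rg)|$, and $h_\Phi$ is of class $\mathcal B$.
\item If $k\in\Mp_v$ and its image fixes $f$, then $R(k)h_\Phi=h_{\omega(k)\Phi}$.
\item An element of $F$ is an exponent of $f$ if and only if it is an exponent of some $h_\Phi$.
\item Let $\Lambda\subset X$ be a lattice and $S$ a finite set of places. Suppose that for $v\notin S$ the character $\psi_v$ is unramified, $\Lambda_v$ is self-dual for $B$, and $f$ is fixed by $\bx(\Lambda_v)$ and $\by(\Lambda_v)$. Then in \textup{(3)} one may take $\Phi$ with component $1_{\Lambda_v}$ at every $v\notin S$.
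\end{enumerate}
\end{lemma}

\begin{proof}
By Parseval, $r\mapsto\vartheta_\Phi(rg)$ has $L^2$-norm $\|\omega(g)\Phi\|_2=\|\Phi\|_2$. This gives the bound in (1). A derivative of $h_\Phi$ is a sum of functions of the same kind, formed from derivatives of $f$ and of $\Phi$, so it is bounded too. Part (2) follows from the definition.

A change of variables using \eqref{eq:jacobi} gives
\begin{equation}\label{eq:shift}
f_{0,\xi}(\by(\mu)r)=f_{\mu,\xi+Q(\mu)}(r),\qquad\mu\in X(F).
\end{equation}
Unfolding the theta series and using \eqref{eq:jacobi} again gives
\begin{equation}\label{eq:unfold}
W_\xi(h_\Phi,g)=\int_{X(\A)}f_{0,\xi}(\by(u)g)\,\overline{\omega(g)\Phi(u)}\,du .
\end{equation}
Thus $\xi$ is an exponent of some $h_\Phi$ exactly when $f_{0,\xi}(\by(u)g)\neq0$ for some $u\in X(\A)$ and $g\in\SL_2(F_\infty)$. By density we may take $u\in X(F)+X(F_\infty)$. Left translation by $\bx(X(\A))$ and $\bz(\A)$ multiplies each $f_{\mu,t}$ by a scalar, so (3) follows from \eqref{eq:shift}.

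In (4), fix $g\in\SL_2(F_\infty)$ and $v\notin S$. The function $u\mapsto f_{0,\xi}(\by(u)g)$ is $\Lambda_v$-periodic. Invariance under $\bx(u')$, for $u'\in\Lambda_v$, shows that it is unchanged on multiplication by $\psi_v(B(u,u'))$. Hence it vanishes unless $u_v\in\Lambda_v$. Now (4) follows from \eqref{eq:unfold}.
\end{proof}

\subsection{Exponents at one place}
Part (2) below is a standard argument in the newform theory of vector-valued modular forms; compare \cite{Bru}.

\begin{proposition}\label{prop:oneplace}
Suppose that $\psi_v$ is unramified. Let $f\neq0$ be a Jacobi function fixed by $\SL_2(O_v)$.
\begin{enumerate}
\item If $f$ has a nonzero exponent, then it has an exponent $\xi$ with $v(\xi)\leq0$.
\item Let $\Lambda'\subset X(F_v)$ be a lattice such that $B(\mu,\Lambda')\subset O_v$ for all $(\mu,t)\in\Supp(f)$. Then $Q(\Lambda')\subset O_v$.
\item Suppose that $\dim X$ is odd. Let $d\neq0$ be an exponent of $f$ such that every exponent in $dF^{\times2}$ has positive valuation at $v$. Then the exponents of $f$ meet infinitely many square classes.
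\end{enumerate}
\end{proposition}

\begin{proof}
For (1), apply Lemma \ref{lem:vanish} to the space of all $h_\Phi$, using Lemma \ref{lem:theta}(2) and (3).

In (2), the Fourier expansion shows that $f(r\bx(u))=f(r)$ for $u\in\Lambda'$ and $r\in\CJ(F_\infty)$. By density this holds for all $r$. Conjugating by $\bw$, we see that $f$ is also fixed by $\by(\Lambda')$. By \eqref{eq:jacobi}, it is then fixed by $\bz(bQ(u))$ for all $b\in O_v$ and $u\in\Lambda'$. Thus $\psi_v(O_vQ(u))=1$, which means that $Q(u)\in O_v$.

Suppose that (3) fails. By Theorem \ref{thm:sieve}, every $h_\Phi$ lies in $\Theta$. By Lemma \ref{lem:hecke}(2), each has only finitely many nonzero components in the spaces $\Theta_{d'}$. The components in $\Theta_d$ form a nonzero space that is stable under the preimage of $\SL_2(O_v)$. All their exponents have positive valuation at $v$. This contradicts Lemma \ref{lem:vanish}, because the functions are genuine.
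\end{proof}

\subsection{Squarefree exponents}

\begin{proposition}\label{prop:jsieve}
Let $f$, $\Lambda$ and $S$ be as in Lemma \ref{lem:theta}\textup{(4)}. Assume that $S$ contains the places above $2$, and that $f$ is fixed by $\SL_2(O_v)$ for $v\notin S$. Suppose that $f$ has an exponent $\xi_0\neq0$. If $\dim X$ is odd, suppose also that $\xi_0\notin\Sel(S)$.

Then the exponents $\xi$ of $f$ with $v(\xi)\in\{0,1\}$ for all $v\notin S$ meet infinitely many square classes.
\end{proposition}

\begin{proof}
Choose $\Phi$ as in Lemma \ref{lem:theta}(4) such that $\xi_0$ is an exponent of $h_\Phi$. For $v\notin S$, the group $\SL_2(O_v)$ fixes $1_{\Lambda_v}$, and hence fixes $h_\Phi$. If $\dim X$ is even, then $h_\Phi\notin\Theta$ because $\xi_0\neq0$. If $\dim X$ is odd, then $h_\Phi\notin\Theta$ by Lemma \ref{lem:hecke}(2). Now apply Theorem \ref{thm:sieve} and Lemma \ref{lem:theta}(3).
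\end{proof}

\part{Proof of the main theorem}\label{part:two}

\section{Fourier--Jacobi coefficients}\label{sec:FJ}
In this section, we return to the groups of \S\ref{ss:main} and relate $\Supp(\varphi)$ to the supports of Jacobi functions. Throughout, $\varphi$ is of class $\mathcal B$ and $S$ is as in Theorem \ref{thm:main}.

\subsection{A chain of Jacobi groups}
In cases (Sp) and (U), let $N_j\subset N$ consist of the $\bn(\beta)$ with $\beta$ supported in the upper left $j\times j$ block. Let $T_j$ be the corresponding block of $T$.

In case (O), put $N_1=\{\bn(be_2)\}$ and $N_2=N$. Write
\[
T=mf_2+te_2+\lambda,\qquad\lambda\in X_0,
\]
and put $T_1=\det T_1=m$ and $T_2=T$.

In all cases, $T_j$ records the restriction to $N_j$ of the character defined by $T$. We set $N_0=1$ and $\det T_0=1$. When $\det T_{j-1}\neq0$, we put
\[
\xi_j(T)=\det T_j/\det T_{j-1}.
\]

Fix $1\leq j\leq n$, and fix a nondegenerate value $T_\flat$ of $T_{j-1}$. We attach to it a quadratic space $(X,Q)$, a lattice $\Lambda\subset X$, and subgroups of $G$.

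\smallskip
\noindent\emph{Cases \textup{(Sp)} and \textup{(U)}.} Take $X=E^{j-1}$, $\Lambda=O_E^{j-1}$ and $Q(u)=u^*T_\flat u$. Embed $\SL_2$ in the coordinates $j$ and $n+j$. With $\bm(A)=\mathrm{diag}(A,A^{*-1})$, put
\[
\bx(u)=\bn\begin{psmallmatrix}0&u\\u^*&0\end{psmallmatrix},\qquad\by(u)=\bm\begin{psmallmatrix}1_{j-1}&u\\0&1\end{psmallmatrix}.
\]
The blocks are extended by zero and by the identity, respectively. We identify a pair $(\mu,t)$ with
\[
T_j=\begin{pmatrix}T_\flat&T_\flat\mu\\\mu^*T_\flat&t\end{pmatrix}.
\]

\smallskip
\noindent\emph{Case \textup{(O)}.} For $j=1$, take $X=0$, and let $\SL_2$ act on the isotropic plane with basis $(e_1,-f_2)$. For $j=2$, take $X=X_0$, $\Lambda=\Lambda_0$ and $Q=-mQ_V$, where $T_\flat=m$, and let $\SL_2$ act on the plane with basis $(e_1,-e_2)$. Each time, $\SL_2$ acts contragrediently on the opposite plane and trivially on $X_0$. For $j=2$, put $\bx(u)=\mathrm E(e_1,u)$ and $\by(u)=\mathrm E(e_2,u)$, and identify $(\mu,t)$ with $T=mf_2+te_2-m\mu$.

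\smallskip
In each case $\xi_j(T)=t-Q(\mu)$. Let $U_j$ be the group generated by $N_{j-1}$, $\bx(X)$ and $\by(X)$. Then $N_{j-1}$ is central in $U_j\rtimes\SL_2$. Direct multiplication shows that pushing out along the linear form $\langle T_\flat,\cdot\rangle$ on $N_{j-1}$ gives the relations \eqref{eq:jacobi}.

Write $W_{T_j}$ for Fourier coefficients along $N_j$. For $g\in G_\infty$, the function $r\mapsto W_{T_\flat}(\varphi,rg)$ on $(U_j\rtimes\SL_2)(\A)$ therefore defines a Jacobi function $f_{T_\flat,g}$. For $v\notin S$, it is fixed by $\SL_2(O_v)$, $\bx(\Lambda_v)$ and $\by(\Lambda_v)$.

\begin{lemma}\label{lem:support}
We have
\[
\bigcup_{g\in G_\infty}\Supp(f_{T_\flat,g})=\{T_j: T\in\Supp(\varphi),\ T_{j-1}=T_\flat\}.
\]
\end{lemma}

\begin{proof}
The coefficient of $f_{T_\flat,g}$ at $T_j$ is the function $r\mapsto W_{T_j}(\varphi,rg)$. It is the sum of the $W_T(\varphi,rg)$ over all $T$ extending $T_j$. This gives one inclusion.

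Conversely, $W_T(\varphi,g)$ is a Fourier coefficient of the function $\nu\mapsto W_{T_j}(\varphi,\nu g)$ on $N(F)\backslash N(\A)$. If it is nonzero, this function is nonzero somewhere on the dense image of $N(F_\infty)$.
\end{proof}

Note that $\dim X$ is odd in only two situations: $j=n$ in the half-integral case, and $j<n$ even in case (Sp).

\subsection{Operations on the support}
We call a place $v\notin S$ \emph{good} if $v\nmid2\fd$ and, in case (O), $\Lambda_{0,v}$ is self-dual. Almost all places are good.

For $v\notin S$, the function $\varphi$ is fixed by $N(F_v)\cap K_v$. So in cases (Sp) and (U), every $T\in\Supp(\varphi)$ has diagonal entries in $O_v$, and its other entries lie locally in $\fD^{-1}$. Here $\fD=2O_F$ in case (Sp), and $\fD$ is the different of $E/F$ in case (U). In case (O) we have $T\in L_v^\vee$.

In particular, at a good place $v$ all the $\det T_j$ are integral. If moreover $\det T_{j-1}$ is a unit, then the lattice $\Lambda_v$ attached to $T_{j-1}$ is self-dual.

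\begin{definition}
Let $v$ be any finite place, and let $\Omega_v\subset J(F_v)$ be compact and open. Choose a Schwartz function $\alpha$ on $J(F_v)$ with $\int\alpha(\beta)\psi_v(\langle T,\beta\rangle)\,d\beta=1_{\Omega_v}(T)$. The \emph{twist} of $\varphi$ by $\Omega_v$ is $\int\alpha(\beta)R(\bn(\beta))\varphi\,d\beta$.
\end{definition}

The twist is a finite linear combination of translates of $\varphi$. It is thus of class $\mathcal B$, and it keeps the invariance of $\varphi$ at all places other than $v$. Its support is $\Supp(\varphi)\cap\Omega_v$.

\begin{lemma}\label{lem:levi}
Let $T\in\Supp(\varphi)$ be nondegenerate.
\begin{enumerate}
\item There is $T'\in\Supp(\varphi)$ with $\det T'_j\neq0$ for all $j$.
\item In the half-integral case, let $w$ be a good place with $w(\det T)$ odd. Then there is $T'\in\Supp(\varphi)$ with $\det T'=\det T$ and $w(\det T'_{n-1})<w(\det T')$.
\item In case \textup{(Sp)}, suppose that $j<n$ and that $T_{j-1}$ and $T_{j+1}$ are nondegenerate. Then the numbers $\xi_j(T')$, for $T'\in\Supp(\varphi)$ with $T'_{j-1}=T_{j-1}$, meet infinitely many square classes.
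\end{enumerate}
\end{lemma}

\begin{proof}
Consider first cases (Sp) and (U). For $A\in\SL_n(E)$ we have $W_{A^*TA}(\varphi,g)=W_T(\varphi,\bm(A)g)$. Hence $\Supp(\varphi)$ is stable under a principal congruence subgroup $\Gamma\subset\SL_n(O_E)$, whose level $\mathfrak n\subset O_F$ is supported on $S$.

The number $\det(A^*TA)_j$ is the Gram determinant of the first $j$ columns of $A$. The flags spanned by the columns of lower unipotent matrices fill an open subset of the flag variety, and a general flag is nondegenerate. The lower unipotent elements of $\Gamma$ are Zariski dense among all lower unipotent matrices. This proves (1).

For (2), diagonalize $T$ by an element of $\SL_n(O_w)$, placing a nonunit entry last. Then approximate this element by one of $\Gamma$.

For (3), replace the $j$-th basis vector $\epsilon_j$ by $\epsilon_j+s\epsilon_{j+1}$, with $s\in\mathfrak n$. The new value of $\xi_j$ is the value at $(1,s)$ of the Schur complement of $T_{j-1}$ in $T_{j+1}$, which is a nondegenerate binary form. It is therefore a nonconstant polynomial in $s$ with simple roots. It has a simple root modulo infinitely many places $v$. For almost all of these, some $s\in\mathfrak n$ gives a value of valuation one at $v$. This proves (3).

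In case (O), the support is likewise stable under $\mathrm E(f_2,u)$ for $u\in\mathfrak n\Lambda_0$. This transformation replaces $m$ by
\[
m-(\lambda,u)-tQ_V(u).
\]
Since $\det T=mt+Q_V(\lambda)\neq0$, this polynomial in $u$ is not identically zero. That gives (1).

In (2) we have $X_0\neq0$. Let $\varpi_w^s$ be the largest power of $\varpi_w$ dividing $T$ in $L_w$. After division by $\varpi_w^s$, the polynomial is nonzero modulo $w$. Its degree is at most $2<q_w$, so it takes a unit value. We obtain $T'$ with $w(\det T'_1)=s$, whereas $w(\det T')\geq2s+1$.
\end{proof}

\subsection{Nondegeneracy}
The next statement is a form of Li's theorem \cite{Li92}. We include a proof because we need it for the support as defined here.

\begin{proposition}\label{prop:nonsingular}
Let $\varphi$ be a cusp form that is not identically zero on $G_\infty$. Then $\Supp(\varphi)$ contains a nondegenerate element.
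\end{proposition}

\begin{proof}
The support is nonempty. Suppose inductively that it contains an element whose block $T_\flat=T_{j-1}$ is nondegenerate. Choose $g$ with $f=f_{T_\flat,g}\neq0$. By Lemma \ref{lem:support}, it suffices to show that $f$ has a nonzero exponent. If it has none, each $h_\Phi$ is constant, by Lemma \ref{lem:vanish} at a place where $h_\Phi$ is spherical.

In a suitable rational representation of $G$, there is a nonzero rational vector that is fixed by $U_j$ and multiplied by $a$ under $\bm(a)\in\SL_2$. In cases (Sp) and (U), take the wedge of the first $j$ basis vectors. In case (O), take $e_1$. By Mahler's criterion, the sets $U_j(\A)\bm(a_y)g$ leave every compact subset of $G(F)\backslash G(\A)$ as $y\to\infty$. Lemma \ref{lem:theta}(1) then shows that the constants $h_\Phi$ are all zero. This contradicts $f\neq0$.
\end{proof}

The following result turns the hypothesis on square classes into a condition at one place, which can be carried through the induction.

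\begin{proposition}\label{prop:odd}
In the half-integral case, suppose that some nondegenerate $T\in\Supp(\varphi)$ has $w(\det T)$ odd at a good place $w$. Then there are infinitely many good places $w'$ for which some nondegenerate $T'\in\Supp(\varphi)$ has $w'(\det T'_{n-1})=0$ and $w'(\det T')$ odd.
\end{proposition}

\begin{proof}
Choose $T$ so that the odd number $w(\det T)$ is as small as possible. By Lemma \ref{lem:levi}(2), we may assume that $T_\flat=T_{n-1}$ is nondegenerate and that $d=\xi_n(T)$ has $w(d)>0$. Choose $g$ such that $d$ is an exponent of $f=f_{T_\flat,g}$.

By Lemma \ref{lem:support} and minimality, every exponent of $f$ in $dF^{\times2}$ has valuation at least $w(d)$. By Proposition \ref{prop:oneplace}(3), the exponents of $f$ meet infinitely many square classes. Hence there are infinitely many places at which some exponent has odd valuation. Almost all of these are good and prime to $\det T_\flat$. Lemma \ref{lem:support} now provides $T'$.
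\end{proof}

\section{The induction and the proofs of the main results}\label{sec:proof}
In this section, we prove Theorem \ref{thm:main} and deduce the two corollaries.

\subsection{Conditions at finitely many places}
For $v\notin S$, consider the following condition on $T$:
\begin{equation}\tag{$\star_{j,v}$}
\begin{cases}
v(\xi_j(T))\leq0&\text{if }v\nmid\fd,\\
v(\xi_j(T))=0&\text{if }v\mid\fd\text{ and }j\text{ is odd},\\
v(\xi_j(T))=-v(\fd)&\text{if }v\mid\fd\text{ and }j\text{ is even}.
\end{cases}
\end{equation}
It is open in $J(F_v)$. If it holds for all $j\leq n$, then $v(d(T))\leq0$.

\begin{lemma}\label{lem:local}
Let $v\notin S$, and let $T\in\Supp(\varphi)$ have $\det T_i\neq0$ for $i\leq j$. If $v\mid\fd$, assume that $T$ satisfies $(\star_{i,v})$ for all $i<j$. Then some $T'\in\Supp(\varphi)$ with $T'_{j-1}=T_{j-1}$ satisfies $(\star_{j,v})$.
\end{lemma}

\begin{proof}
Choose $f=f_{T_{j-1},g}$ having $\xi_j(T)$ as an exponent. By Lemma \ref{lem:support}, it suffices to find a suitable exponent of $f$. If $v\nmid\fd$, this is Proposition \ref{prop:oneplace}(1).

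Suppose that $v\mid\fd$. We are then in case (Sp) or (U), and $E_v$ is a field. Let $\mathcal O$ be its valuation ring and $\fP$ its maximal ideal. Let $\delta$ generate $\fD\mathcal O$, so that $v(\delta\bar\delta)=v(\fd)$. Every $(\mu,t)\in\Supp(f)$ has $\mu\in\Lambda_v^\vee$ and $t\in O_v$, and $Q$ is integral on $\Lambda_v$. For even $i<j$, the matrix $\delta T_i$ is integral. By hypothesis its determinant is a unit.

If $j$ is odd, it follows that $\Lambda_v^\vee=\Lambda_v$. All exponents are then integral at $v$, and Proposition \ref{prop:oneplace}(1) gives one that is a unit.

If $j$ is even, the self-dual sublattice $\Lambda_1=\mathcal O^{j-2}$ splits off orthogonally. Thus
\[
\Lambda_v=\Lambda_1\perp\mathcal Op,\qquad\Lambda_v^\vee=\Lambda_1\perp\delta^{-1}\mathcal Op,
\]
where $Q(p)=\xi_{j-1}(T)$ is a unit. The form $Q$ is not integral on $\Lambda'=\Lambda_1\perp\fP^{-1}p$. The dual of $\Lambda'$ is $\Lambda_1\perp\delta^{-1}\fP p$. By Proposition \ref{prop:oneplace}(2), some $(\mu,t)\in\Supp(f)$ has $\mu=\mu_1+\alpha p$, with $\mu_1\in\Lambda_1$ and $\alpha\in\delta^{-1}\mathcal O^\times$. The corresponding exponent $t-Q(\mu_1)-\alpha\bar\alpha Q(p)$ has valuation $-v(\fd)$.
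\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Enlarge $\Sigma$ so that every place outside $S\cup\Sigma$ is good.

\smallskip
\noindent\emph{Step 1: preliminary twists.}
Choose $T^0\in\CT$. In the half-integral case, choose it with $\det T^0\notin\Sel(S\cup\Sigma)$. Twist $\varphi$ at the places of $S$ by small neighborhoods of $T^0$. We may then assume that $T^0\in\Supp(\varphi)\subset\Omega$.

In the half-integral case, Proposition \ref{prop:odd} gives a good place $w\notin\Sigma$ and a compact open set $\Omega_w$ meeting $\Supp(\varphi)$, such that
\begin{equation}\label{eq:w}
w(\det T_{n-1})=0\quad\text{and}\quad w(\det T)\text{ is odd}\qquad\text{for all }T\in\Omega_w .
\end{equation}
Let $\varphi_1$ be the twist of $\varphi$ by $\Omega_w$, and put $S_1=S\cup\{w\}$. In the other cases, put $\varphi_1=\varphi$ and $S_1=S$.

By Lemma \ref{lem:levi}(1), some $T\in\Supp(\varphi_1)$ has all $\det T_j\neq0$. Choose a place $w_0\notin S_1\cup\Sigma$ at which all these determinants are units. Twist both $\varphi$ and $\varphi_1$ by a neighborhood of $T$ in $J(F_{w_0})$ on which they remain units. Add $w_0$ to $S$ and to $S_1$; the required inequality at $w_0$ now holds automatically. From now on, every element of either support has $\det T_j\neq0$ for all $j$.

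\smallskip
\noindent\emph{Step 2: the inductive statement.}
We say that $T$ is \emph{$j$-fundamental} if
\begin{enumerate}
\item[(a)] $v(\det T_j)\leq1$ for all $v\notin S_1\cup\Sigma$, and
\item[(b)] $(\star_{i,v})$ holds for all $i\leq j$ and all $v\in\Sigma$.
\end{enumerate}
Every element of $\Supp(\varphi_1)$ is $0$-fundamental. Let $1\leq j\leq n$, and suppose that $T\in\Supp(\varphi_1)$ is $(j-1)$-fundamental. Put $T_\flat=T_{j-1}$ and
\[
\Sigma'=\Sigma\cup\{v\notin S_1\cup\Sigma: v(\det T_\flat)=1\}.
\]

We go through the places $v\in\Sigma'$ one at a time. At $v$, we apply Lemma \ref{lem:local}, and then twist by a neighborhood of the resulting index on which $(\star_{j,v})$ holds. This preserves the invariance at the places not yet treated.

We obtain a twist $\varphi_1'$ of $\varphi_1$. Its support contains an index with block $T_\flat$, and every index in its support satisfies $(\star_{j,v})$ for all $v\in\Sigma'$. For $v\notin S_1\cup\Sigma'$, the function $\varphi_1'$ is $K_v$-invariant, $\det T_\flat$ is a unit, and $\Lambda_v$ is self-dual.

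\smallskip
\noindent\emph{Step 3: the sieve.}
Suppose that $j<n$, or that we are not in the half-integral case. Choose $T'\in\Supp(\varphi_1')$ with $T'_{j-1}=T_\flat$. If $\dim X$ is odd, we are in case (Sp) with $j<n$. By Lemma \ref{lem:levi}(3), applied to $\varphi_1'$, we may then assume that $\xi_j(T')\notin\Sel(S_1\cup\Sigma')$.

By Lemma \ref{lem:support}, $\xi_j(T')$ is an exponent of one of the Jacobi functions $f_{T_\flat,g}$ attached to $\varphi_1'$. Apply Proposition \ref{prop:jsieve} to this function and the set $S_1\cup\Sigma'$. It gives indices $T''\in\Supp(\varphi_1')$ with
\[
T''_{j-1}=T_\flat,\qquad v(\xi_j(T''))\leq1\quad\text{for all }v\notin S_1\cup\Sigma',
\]
and the numbers $\xi_j(T'')$ meet infinitely many square classes.

Each $T''$ is $j$-fundamental. Indeed, (b) holds by construction. For (a), write $\det T''_j=\det T_\flat\cdot\xi_j(T'')$. At $v\in\Sigma'\setminus\Sigma$, the first factor has valuation $1$ and the second has valuation at most $0$. At $v\notin S_1\cup\Sigma'$, the first is a unit and the second has valuation at most $1$.

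Outside the half-integral case, induction up to $j=n$ proves the theorem.

\smallskip
\noindent\emph{Step 4: the last step in the half-integral case.}
Here the induction gives an $(n-1)$-fundamental element of $\Supp(\varphi_1)$. Carry out Step 2 with $j=n$, and choose $T'\in\Supp(\varphi_1')$ with $T'_{n-1}=T_\flat$. Let $\varphi'$ be obtained from $\varphi$ by the same twists at $\Sigma'$, but without the twist at $w$. Then $\varphi'$ is $K_w$-invariant, and $T'\in\Supp(\varphi')$.

By \eqref{eq:w}, the lattice $\Lambda_w$ is self-dual and $\xi_n(T')\notin\Sel(S\cup\Sigma')$. So Proposition \ref{prop:jsieve} applies to a Jacobi function attached to $\varphi'$, with the set $S\cup\Sigma'$. As in Step 3, we obtain $n$-fundamental indices $T''\in\Supp(\varphi)$ whose determinants meet infinitely many square classes. They also satisfy $w(\det T'')\leq1$. This proves the theorem. \qed

\subsection{Proofs of the corollaries}

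\begin{proof}[Proof of Corollary \ref{cor:classical}]
Take $F=\Q$ and the standard character $\psi$. Let $K_f\subset G(\A_f)$ be the compact open subgroup defining the level. The form $f$ gives a function on $G(\Q)G_\infty K_f$ in the usual way, and we extend it by zero. The result $\varphi$ is of class $\mathcal B$, and $\Supp(\varphi)=\{T:a(T)\neq0\}$. All these indices are positive, because $f$ is cuspidal.

In (1) and (2), take $S=\emptyset$, and let $\Sigma$ consist of the primes dividing $D_E$, respectively $2\det L$. In (1), the conditions $(\star_{j,v})$ show that the resulting discriminants are units at $\Sigma$. In (3), let $S$ consist of the primes dividing $M$, and let $\Omega$ be the given congruence class.

It remains to check the hypothesis on square classes in the half-integral case. Let $a(T^0)\neq0$. In (2), put $\epsilon=e_2$. In (3), put $\epsilon=\mathrm{diag}(0,\dots,0,M^r)$. By the classical theta decomposition of Fourier--Jacobi coefficients, the series
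\[
\sum_{s\in\Z}a(T^0+s\epsilon)\,e^{2\pi i\,\xi_n(T^0+s\epsilon)\tau}
\]
is a nonzero holomorphic modular form for a congruence subgroup. Its weight is $k-(l-2)/2$ in (2) and $k-(n-1)/2$ in (3). By assumption, this half-integer is at least $5/2$.

By a theorem of Vign\'eras \cite{Vig}, a nonzero holomorphic form of half-integral weight whose exponents lie in finitely many square classes has weight $1/2$ or $3/2$. Hence the hypothesis holds, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bessel}]
We are in case (O). The space $J$ is that of traceless $2\times2$ matrices, with the determinant form and the lattice of integral matrices. Theorem \ref{thm:main} gives indices $T$ for which the algebras $F'=F[T]$ run through infinitely many quadratic fields, and for which $v(\det T)\in\{0,1\}$ for all $v\notin S$. Thus $O_v[T]$ is the maximal order of $F'_v$ for every $v\notin S$.

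The stabilizer of $T$ in $\SO(J)=\mathrm{PGL}_2$ is the torus $F'^\times/F^\times$. Choose $g\in G_\infty$ with $W_T(\varphi,g)\neq0$. Then $\tau\mapsto W_T(\varphi,\tau g)$ is a nonzero continuous function on the compact group $\A^\times F'^\times\backslash\A_{F'}^\times$. For $v\notin S$, it is invariant under $O_v[T]^\times\subset\GL_2(O_v)$. Any character occurring in its Fourier expansion has the required property.
\end{proof}

\end{document}
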